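# Birman–Murakami–Wenzl algebras for all complex reflection groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite complex reflection group $W$ we define a quotient of the group algebra of its braid group by relations of rank at most two. We prove that it is finite dimensional and semisimple, and that it is a flat deformation of the Brauer–Chen algebra of $W$. For finite Coxeter groups we give an explicit presentation. The main tool is a curve-shortening argument. It also proves the Malle–Rouquier parabolic freeness conjecture for Hecke algebras, and gives a classification-free proof of the Broué–Malle–Rouquier freeness theorem.

## 1. Introduction

The Birman–Murakami–Wenzl (BMW) algebra is a quotient of the braid group algebra which deforms the Brauer algebra. Cohen, Gijsbers and Wales [CGW1] extended it to simply laced types, and stated the expectation that BMW algebras exist for the other Coxeter types too. The Brauer algebras of type B of Cohen and Liu [CL], obtained by folding, belong to that programme. Chen [Ch1] took a different route and attached to every complex reflection group a Brauer algebra $\mathrm{Br}(W)$ carrying a flat connection. Marin [Ma2] predicted a corresponding BMW algebra of finite rank for every $W$.

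The best previous results are these.

* In types ADE the structure of the BMW algebra is known [CGW1, CGW2, CW]. For $G(m,1,n)$ there is the different, cyclotomic construction [HO].
* Chen [Ch2] proposed relations for all Coxeter groups and determined the resulting algebra in rank two. His conjecture that these algebras are the monodromy deformations of his Brauer algebras is reported as open in [An].
* Neaime [Ne] proposed an algebra for $G(e,e,n)$, with a conjecture on its structure.
* Andreou [An] determined the dimension and the simple modules of $\mathrm{Br}(W)$ for every $W$.

Monodromy gives a lower bound for the dimension of a BMW algebra. The difficulty is the upper bound: an algebra defined by local relations need not even be finite dimensional.

Let $W\subset U(V)$ be a finite reflection group, $X$ the complement of its reflecting hyperplanes, and $B=B(W)=\pi_1(X/W)$. Let $d_H$ be the order of the pointwise stabiliser $W_H$ of a hyperplane $H$. Take indeterminates $t_H,u_{H,0},\dots,u_{H,d_H-1}$ depending only on the orbit of $H$, normalised by $\prod_j u_{H,j}=(-1)^{d_H-1}$. Put $f_H(x)=\prod_j(x-u_{H,j})$, and let $F$ be an algebraic closure of $\mathbb Q(u,t)$.

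**Theorem A.** *There are ideals $J_P\subset F[B(P)]$, for the parabolic subgroups $P$ of rank at most two, such that the algebra*
$$\mathrm{BMW}(W)=F[B]\big/\langle J_P:\ \operatorname{rank}P\le 2\rangle$$
*has the following properties.*

1. *Each braided reflection $\sigma$ around $H$ satisfies $(\sigma-t_H)f_H(\sigma)=0$. The quotient by the elements $f_H(\sigma)$ is the Hecke algebra of $W$.*
2. *After extension of scalars, the monodromy of Chen's connection is an isomorphism from $\mathrm{BMW}(W)$ onto $\mathrm{Br}(W)$. In particular $\mathrm{BMW}(W)$ is semisimple of dimension $\dim\mathrm{Br}(W)$.*
3. *After extension of scalars, $\mathrm{BMW}(W)$ is the generic fibre of a free algebra over a discrete valuation ring whose special fibre is $\mathrm{Br}(W)$.*

The ideals $J_P$ are defined in §6. One consequence is that all the monodromy representations, including Marin's generalised Krammer representations [Ma1], are defined over a finite extension of $\mathbb Q(u,t)$.

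Now let $W$ be a finite Coxeter group. For an Artin generator $a$, write the parameters as $t_a,q_a,-q_a^{-1}$ and put
$$z_a=q_a-q_a^{-1},\qquad E_a=1-(a-a^{-1})/z_a .$$
For an ordered pair $(a,b)$ of generators, put $c=ab$. A subscript $(i)$ means $a$ if $i$ is even and $b$ if $i$ is odd.

**Theorem B.** *For a finite Coxeter group, $\mathrm{BMW}(W)$ is the quotient of the Artin group algebra by $(a-t_a)(a-q_a)(a+q_a^{-1})=0$ and the following relations, for each ordered pair $(a,b)$ with Coxeter label $m\ge3$.*

* *If $m=2k+1$:* $\quad c^mE_a=t_a^2E_a$, *and* $E_ac^iE_a=E_a$ *for* $1\le|i|\le k$.
* *If $m=2k$:* $\quad (c^k-t_aq_{(k)})(c^k+t_aq_{(k)}^{-1})E_a=0$, *and* $z_aE_ac^iE_a=(z_{(i)}+z_{(i+k)}c^k)E_a$ *for* $1\le i<k$.

This gives BMW algebras of types $B_n$, $F_4$, $H_3$ and $H_4$. For odd $m$ the relations are equivalent to Chen's, so for $H_3$, $H_4$ and the odd dihedral groups we obtain his conjecture. For even $m$, see the remark in §7.

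The method also settles a conjecture on the generic Hecke algebra $\mathcal H(W)$ over its Laurent polynomial ring of definition.

**Theorem C.** *For every parabolic subgroup $P$ of $W$, the algebra $\mathcal H(W)$ is a free left and right $\mathcal H(P)$-module of rank $|W|/|P|$.*

This was conjectured by Malle and Rouquier [MR]. It was known for real groups and for a list of further pairs $(W,P)$; see [CCPP, §2.3]. The case $P=1$ is the freeness conjecture of [BMR], whose earlier proofs use the classification and computers. Our proof of Theorem C uses neither. Theorem A uses the classification only in rank three.

Theorems A and B concern generic parameters. We do not claim freeness of $\mathrm{BMW}(W)$ over a Laurent polynomial ring; the analogous statement for $\mathrm{Br}(W)$ fails for $G_{25}$ and $G_{32}$ [An]. The algebra we deform is Chen's, which differs from the folded algebra of [CL].

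The geometric ideas behind §3 are Birkhoff's curve shortening and Frankel's argument on positively curved spaces. Hecke algebras over formal parameter rings have been related to path spaces of orbifolds by Honda, Krutowski, Tian and Yuan; see [HKTY].

## 2. Monodromy

### Notation

Choose a unit normal $\alpha_H$ for each hyperplane $H$. For an intersection $D$ of hyperplanes, $D^\circ$ is the set of its points lying on no further hyperplane. Two hyperplanes are *transverse*, written $H\pitchfork K$, if they are distinct and no third hyperplane contains $H\cap K$. They are then orthogonal.

A *small ball at $p$* is an open ball centred at $p$ which meets only the hyperplanes through $p$. It defines a map $B(W_p)\to B$, up to conjugacy. We identify equivariant local systems on the regular part of the ball with those on the hyperplane complement of $W_p$.

Let $\Bbbk\supset\mathbb C$ be an algebraically closed field. Fix conjugation-invariant scalars $\mu_s$, for reflections $s$, and $\delta_H$. Until §6 we assume only:

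> for each $H$, the scalars $\delta_H$ and $\mu_s$ $(1\ne s\in W_H)$ are linearly independent over $\mathbb C$.

This hypothesis passes to parabolic subgroups.

Following [Ma2, An], the algebra $\mathrm{Br}(W)$ is generated by $\Bbbk W$ and elements $e_H$, with relations
$$we_Hw^{-1}=e_{wH},\qquad e_H^2=\delta_He_H,\qquad se_H=e_H\quad(s\in W_H),$$
$$e_He_K=e_Ke_H\quad (H\pitchfork K),\qquad e_He_K=\sum_{s:\,sK=H}\mu_s\,se_K\quad(H\ne K\text{ not transverse}).$$
The last sum is over reflections; these all fix $H\cap K$ pointwise.

The algebra is spanned by the elements $e_Tw$, where $T$ is a set of pairwise transverse hyperplanes and $e_T=\prod_{H\in T}e_H$. Multiplying such an element by $e_{H'}$ on the left and then by $e_H$ on the right gives
$$e_{H'}\mathrm{Br}(W)e_H=\operatorname{span}\{e_Tw:\ H'\in T,\ wH\in T\}.\tag{1}$$

Put $\mathcal O=\Bbbk[[h]]$ and $\mathbb K=\Bbbk((h))$. An $\mathcal O$-module is called *finite* if it is finitely generated. Let
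$$\varphi_H=\sum_{1\neq s\in W_H}\mu_ss,\qquad \tau_H=\varphi_H-e_H,\qquad \omega=\frac1{2\pi i}\sum_H\tau_H\,d\log\langle x,\alpha_H\rangle .$$
The connection $d-h\omega$ is flat and $W$-equivariant [Ch1, Ma2]. Let $\rho_W:\mathbb K[B]\to \mathrm{Br}(W)\otimes\mathbb K$ be its monodromy. The next lemma is standard; compare [Ma1].

**Lemma 1.** *On a small ball at $p$, the connection is equivalent to the connection of $W_p$ by a holomorphic $W_p$-equivariant gauge transformation congruent to $1$ modulo $h$.*

*Proof.* Let $\xi$ be the Euler vector field centred at $p$, and let $\omega_p$ be the form of $W_p$. Then $\omega_p(\xi)$ is constant, and $(\omega-\omega_p)(\xi)$ vanishes at $p$. So the equation $\xi G=h(\omega(\xi)G-G\omega_p(\xi))$, with $G(p)=1$, has a unique solution, found order by order in $h$.

The transformed form $\omega'$ has $\omega'(\xi)=\omega_p(\xi)$. By flatness, its homogeneous part of degree $j>0$ is killed by the invertible operator $j-h\operatorname{ad}\omega_p(\xi)$. Hence $\omega'=\omega_p$. ∎

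Thus a braided reflection $\sigma$ around $H$ maps to a conjugate of $s_H\exp(h\tau_H/d_H)$, where $s_H$ generates $W_H$. Let $\chi_j$ be the characters of $W_H$, with $\chi_0=1$. We set
$$u_{H,j}=\chi_j(s_H)\,e^{h\chi_j(\varphi_H)/d_H},\qquad t_H=u_{H,0}\,e^{-h\delta_H/d_H}.\tag{2}$$
Then $\rho_W$ kills $(\sigma-t_H)f_H(\sigma)$, and it sends
$$\varepsilon(\sigma)=f_H(\sigma)/f_H(t_H)$$
to an idempotent congruent to $e_H/\delta_H$ modulo $h$. Our hypothesis gives $t_H^{d_H}\ne u_{H,j}^{d_H}$ for all $j$.

### The integral statement

Let $A(W)$ be the quotient of $\mathbb K[B]$ by the ideal generated by the kernels of $\rho_P$, for $P$ parabolic of rank at most two. Let $\Lambda(W)\subset A(W)$ be the $\mathcal O$-subalgebra generated by $B$ and the idempotents $\varepsilon(\sigma)$. No completion is taken.

By Lemma 1, $\rho_W$ factors through $A(W)$. By Nakayama's lemma, it maps $\Lambda(W)$ onto $\mathrm{Br}(W)\otimes\mathcal O$.

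**Theorem 2.** *The map $\rho_W:\Lambda(W)\to\mathrm{Br}(W)\otimes\mathcal O$ is an isomorphism.*

In rank at most two this holds by definition.

**Lemma 3.** *Theorem 2 holds for $W$ if $\Lambda=\Lambda(W)$ is finite.*

*Proof.* Modulo $h$ we have $f_H(x)\equiv x^{d_H}-1$ and $f_H(t_H)\equiv0$. So $\sigma^{d_H}=1$ in $\Lambda/h\Lambda$, and $B$ maps to this algebra through $W$. The class of $\varepsilon(\sigma)$ then depends only on $H$; call it $e_H/\delta_H$.

These classes satisfy the relations of $\mathrm{Br}(W)$, since every relation other than equivariance lives in a parabolic subgroup of rank at most two. So $\Lambda/h\Lambda$ is a quotient of $\mathrm{Br}(W)$. Being finite and torsion-free, $\Lambda$ is free of rank at most $\dim\mathrm{Br}(W)$. The surjection $\rho_W$ is therefore bijective. ∎

A *system* is a $W$-equivariant local system of torsion-free $\mathcal O$-modules on $X$ which satisfies $(\sigma-t_H)f_H(\sigma)=0$ and is preserved by every $\varepsilon(\sigma)$. It is a *BMW system* if its fibre is a $\Lambda(W)$-module. Both notions restrict to small balls.

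## 3. Straightening paths

In this section $M$ is one of two things:

* a system, with coefficient ring $R=\mathcal O$; or
* the local system of the regular $\mathcal H(W)$-module, with $R$ the ring of definition of $\mathcal H(W)$ and $\varepsilon=0$.

In both cases $f_H$ is monic with invertible constant term, and $f_H(\sigma)\in R\,\varepsilon(\sigma)$.

Let $Z=\bigcup_H H^\circ$. Near $p\in H^\circ$, the local idempotent $\varepsilon_H$ is an endomorphism of $M$ whose image has scalar monodromy. Put $M_p=\varepsilon_HM_{p+r\alpha_H}$ for small $r>0$. These modules form a local system $M^H$ on $H^\circ$.

A *path* is a rectifiable path in $X\cup Z$ made of finitely many pieces, each contained in $Z$ or with interior in $X$. It is *plain* if its interior lies in $X$, and *marked* otherwise. Its *operator* is obtained by parallel transport, applying $\varepsilon_H$ on arrival at $H^\circ$ and the inclusion on leaving. This is well defined up to a unit of $R$, which does not affect spans.

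We work modulo $W$: a path from $x$ to $y$ may end at any $wy$, and its operator is then followed by $w^{-1}$. We identify paths with their operators.

Let $\mathcal E$ be the linear category on the points of $Z$ generated by $W$ and all paths with both ends in $Z$. Such a path is *local at $p$* if it lies in a small ball at $p$.

A pair $(x,y)\in X^2$ is *generic* if no ratio $\langle wy,\alpha_H\rangle/\langle x,\alpha_H\rangle$ is real. The real plane through $x$ and $wy$ then meets the hyperplanes only at $0$. A point $x\in X$ is *generic* if, for each $H$, the perpendicular $\pi_H(x)$ from $x$ to $H$ meets no other hyperplane. These conditions are open and dense in each variable, and they pass to parabolic subgroups.

**Proposition 4.**

**(a)** *If $(x,y)$ is generic, a plain path from $x$ to $y$ of length $<r$ is a linear combination of segments $[x,wy]$ and marked paths from $x$ to $y$, all of length $<r$.*

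**(b)** *If $x$ is generic, a path from $x$ to $Z$ of length $<r$ lies in $\sum_{d(x,H)<r}\mathcal E\circ\pi_H(x)$. The same holds for paths from $Z$ to $x$, with the order reversed.*

**(c)** *$\mathcal E$ is generated by $W$ and the paths local at points $p$ with $\operatorname{rank}W_p\le2$.*

*Proof.* We use induction on the rank $n$. In (b) it suffices to treat plain paths, by cutting at the first mark. The two directions in (b) have the same proof.

We may assume $V^W=0$. Indeed, the $V^W$-component of a path does not affect its operator, and the length is least when that component moves linearly, in proportion to the arclength of the other component.

**Rank one.** Only (a) needs proof. Let $\theta$ be the total angle through which the path turns. If $|\theta|<\pi$, the path is homotopic to a segment. Otherwise $r>|x|+|y|$. The relation $f_H(\sigma)\in R\varepsilon$ relates the paths with angles $\theta,\theta\mp2\pi/d_H,\dots,\theta\mp2\pi$ to the marked path $x\to0\to y$, and its extreme coefficients are units. Repeated use brings all angles into $(-\pi,\pi)$. All resulting paths have length at most $|x|+|y|$.

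From now on $n\geq 2$.

**Step 1: passage to the sphere.** Let $S$ be the unit sphere. For $r\ge 0$, let $\mathcal E_r\subset\mathcal E$ be generated by $W$, the paths local at nonzero points, and the paths on $S$ from $Z$ to $Z$ of length $<r$. We shall prove two statements for every $r$:

* $(a_r)$: statement (a) on $S$, with shortest great-circle arcs in place of segments;
* $(b_r)$: statement (b) on $S$, with spherical distances and perpendiculars, and with $\mathcal E_r$ in place of $\mathcal E$.

To compare flat and spherical lengths, develop a path $\gamma$ into the plane as $|\gamma|e^{i\theta}$, where $\theta$ is the arclength of its radial projection. This preserves length. So a path from $x$ to $y$ whose projection has length $\theta$ has length at least
$$\big|\,|x|-|y|e^{i\min(\theta,\pi)}\big| .$$
Radial rescaling does not change the operator. It attains this bound if $\theta<\pi$, and approaches it otherwise. If the radius of the endpoint is free, the bound is $|x|\sin\min(\theta,\pi/2)$.

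It follows that the statements $(a_r)$ and $(b_r)$, for all $r$, imply (a) and (b).

Conversely, a short path on $S$ lies well inside a small ball at some $p\in S$. Rescale it, apply the induction hypothesis to $W_p$, and project back. The coefficients in (b) can be contracted into the ball, so they are local. By compactness of $S$, the statements $(a_r)$ and $(b_r)$ hold for all small $r$.

**Step 2: cutting.** Let each of $\mathcal C$ and $\mathcal D$ be either a $W$-orbit in $S$ or the set of great spheres $H\cap S$. Suppose given plain paths $\gamma_i$ on $S$ from $\mathcal C$ to $\mathcal D$, with lengths tending to $\ell>0$. Parametrise them on $[0,\ell]$ at constant speed. A subsequence converges uniformly to a $1$-Lipschitz curve $\gamma$.

For almost every $s$, the point $x_0=\gamma(s)$ has the following property.

> At most one $C\in\mathcal C$ has $d(x_0,C)=s$, and at most one $D\in\mathcal D$ has $d(x_0,D)=\ell-s$. If both exist, the shortest arcs from $x_0$ to $C$ and to $D$ form a single geodesic.

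To see this, discard the following values of $s$: those where $\gamma$ is not differentiable; those with $s$ or $\ell-s$ in $\{\pi/2,\pi\}$; and the isolated points of the sets $\{s:d(\gamma(s),C)=s\}$ and $\{s:d(\gamma(s),D)=\ell-s\}$.

If $d(x_0,C)=s$ for a remaining $s$, then $d(\cdot,C)$ is smooth at $x_0$ with unit gradient, and its derivative along $\gamma$ is $1$. So its gradient is $\gamma'(s)$. Distance and gradient together determine $C$: follow the geodesic back for time $s$, and take its endpoint, or the hyperplane orthogonal to its final tangent vector. In the same way the gradient of $d(\cdot,D)$ is $-\gamma'(s)$. This proves the property.

Fix such an $s$ close to $\ell/2$. If $C$ and $D$ both exist, call $(C,D)$ the *exceptional pair*.

Take a small $\kappa>0$ and a sufficiently generic $x'$ much closer than $\kappa$ to $x_0$. For large $i$, reroute $\gamma_i$ through $x'$ by a short detour in $X$, traversed there and back. This cuts $\gamma_i$ into halves of lengths $<s+\kappa$ and $<\ell-s+\kappa$.

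When we straighten the two halves, we obtain *broken arcs* $C\to x'\to D$, each made of two shortest arcs. Since $\kappa$ is small, only pairs with $d(x_0,C)\le s$ and $d(x_0,D)\le\ell-s$ occur. Hence, for $x'$ close enough to $x_0$:
$$\text{every broken arc that occurs has length }<\ell\text{, except possibly the exceptional one.}\tag{3}$$

**Step 3: proof of $(a_r)$.** It suffices to deduce $(a_r)$ from the statements with bounds at most $r/2$. Fix $(x,y)$, and suppose that counterexamples exist. Let $\ell<r$ be the infimum of their lengths, and apply Step 2 to counterexamples $\gamma_i$.

Straighten both halves. The marked terms have length $<\ell+2\kappa<r$, so they are allowed. By (3), the exceptional broken arc must exist and be a counterexample, for every generic $x'$ near $x_0$.

The geodesic from $C$ to $D$ through $x_0$ avoids the hyperplanes, and $\ell\neq\pi$, because $(x,y)$ is generic. If $\ell<\pi$, this geodesic is an allowed arc, and the broken arc is homotopic to it. Otherwise $\pi<\ell<2\pi$. Moving $x_0$ a distance $\lambda$ orthogonally to the geodesic changes the length of the broken arc by
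$$\tfrac12\lambda^2\big(\cot s+\cot(\ell-s)\big)+O(\lambda^4)<0 .$$
So some $x'$ gives a counterexample shorter than $\ell$. Both cases are contradictions.

**Step 4: proof of $(b_r)$.** Again assume the statements with bounds at most $r/2$. Fix $x$, let $\ell<r$ be the infimum of the lengths of plain counterexamples, and apply Step 2.

Straighten the first half by Step 3. A marked term reaches $Z$ after length $<\ell$, and the rest of it lies in $\mathcal E_r$. So it belongs to the required span. In the other terms, straighten the second half. As before, the exceptional broken arc must be a counterexample for every generic $x'$ near $x_0$.

The geodesic from $C$ through $x_0$ meets $D=H\cap S$ orthogonally, at a point $p$. Since $x$ is generic, $\ell\ne\pi/2$. If $\ell<\pi/2$, this geodesic is $\pi_H(C)$, and the broken arc differs from it by a short transport along $H^\circ$. Otherwise $\pi/2<\ell<3\pi/2$. Replacing $x_0$ by $x_0\cos\lambda+ip\sin\lambda$ changes the length by
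$$\tfrac12\lambda^2\big(\cot s-\tan(\ell-s)\big)+O(\lambda^4)<0 .$$
Again both cases are contradictions.

**Step 5: proof of (c).** There is nothing to prove if $n=2$. For $n\ge3$ it suffices, by induction, to show $\mathcal E=\mathcal E_0$.

Suppose not. Let $\ell$ be the infimum of the lengths of plain paths on $S$ from $Z$ to $Z$ that are not in $\mathcal E_0$. Short paths are local, so $\ell>0$, and $\mathcal E_\ell=\mathcal E_0$. Apply Step 2, and straighten both halves by Step 4. The coefficients lie in $\mathcal E_0$. So the exceptional broken arc $H\to x'\to K$ is outside $\mathcal E_0$ for every generic $x'$ near $x_0$.

Since $n\ge3$, there is a nonzero $v\in H\cap K$ with $\operatorname{Re}\langle x_0,v\rangle\ge0$. For small $\lambda>0$, the point $(x_0+\lambda v)/|x_0+\lambda v|$ is strictly closer than $x_0$ to both $H$ and $K$. This contradicts the definition of $\ell$. ∎

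### Proof of Theorem C

In the Hecke case marked paths vanish. The operators from $x$ to $y$ form a free $\mathcal H(W)$-module of rank one. By Proposition 4(a), this module is spanned over $R$ by the $|W|$ segments $[x,wy]$. A spanning set of $\mathcal H(W)$ of size $|W|$ is a basis [BMR, proof of Theorem 4.24]. So $\mathcal H(W)$ is free of rank $|W|$.

Write $P=W_p$. Choose $y$ so that the segments $[p,wy]$ meet no hyperplane except at $p$. Then take $x$ very close to $p$, with $(x,y)$ generic.

Fix $w$. For $v\in P$, the segment $[x,vwy]$ is a translate of $[v^{-1}x,wy]$. The latter is homotopic to a path in a small ball at $p$, followed by a final part of $[p,wy]$ which does not depend on $v$. So one element for each coset $Pw$ suffices to generate $\mathcal H(W)$ over $\mathcal H(P)$.

We obtain a surjection $\mathcal H(P)^{|W|/|P|}\to\mathcal H(W)$ between free $R$-modules of the same rank. It is therefore an isomorphism. Reversing the paths treats the other side. ∎

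## 4. Restriction to a hyperplane

Let $W^H$ be the parabolic subgroup fixing $\alpha_H$. It acts on $H$ as a reflection group of smaller rank than $W$. Its hyperplanes are the $H\cap K$ with $K\perp H$. Two of them are transverse exactly when the corresponding hyperplanes of $W$ are.

**Lemma 5.** *Let $M$ be a BMW system.*

**(a)** *$M^H$ extends to a system for $W^H$. Its idempotent along $H\cap K$ is the restriction of $\varepsilon_K$ if $K\pitchfork H$, and is zero otherwise.*

**(b)** *If Theorem 2 holds for the parabolic subgroups of rank three, then $M^H$ is a BMW system.*

*Proof.* Part (a) is local at points with stabiliser of rank two, and part (b) at points with stabiliser of rank at most three. So we may assume that Theorem 2 holds for $W$. Then $M\otimes\mathbb K$ is the local system of $d-h\omega$ on a $\mathrm{Br}(W)\otimes\mathbb K$-module $U$.

Taking leading coefficients along $H$ identifies $M^H\otimes\mathbb K$ with the flat sections of the restricted connection on $e_HU$. Its residue along a codimension-two intersection $D\subset H$ is $\sum_{K\supset D,\,K\ne H}\tau_K$.

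If $D$ is a transverse intersection $H\cap K$, this residue is $\tau_K$. Otherwise the terms $e_Ke_H$ cancel exactly the terms $\mu_sse_H$ with $sH\ne H$. Thus
$$\sum_{K\supset D,\ K\ne H}\tau_Ke_H=\begin{cases}\varphi_Ke_H&\text{if some }K\supset D\text{ is orthogonal to }H,\\0&\text{otherwise.}\end{cases}\tag{4}$$

Let $W^H$ act on $e_HU$. For $K\perp H$, let the generator $e_K$ act as itself if $K\pitchfork H$, and as zero otherwise. This defines a $\mathrm{Br}(W^H)$-module, for two reasons. A reflection taking one hyperplane orthogonal to $H$ to another lies in $W^H$. And $W^H$ preserves transversality to $H$.

By (4), the restricted connection is Chen's connection for this module. Both assertions follow. ∎

Let $\mathcal T_H$ be the linear category on $H^\circ$ generated by transports along $H^\circ$ and the local idempotents $\varepsilon_K$ with $K\pitchfork H$.

If $H\pitchfork K$, the local braid group at a point of $(H\cap K)^\circ$ is abelian. We get a local system $M^{HK}=\varepsilon_H\varepsilon_KM$ on $(H\cap K)^\circ$, equal to both $(M^H)^K$ and $(M^K)^H$. The *jump* from $H$ to $K$ is the composite
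$$M^H\xrightarrow{\ \mathrm{pr}\ }M^{HK}\xrightarrow{\ \mathrm{in}\ }M^K$$
near such a point. Jumps at different points differ by transports. Jumping there and back gives $\varepsilon_K\in\mathcal T_H$.

**Lemma 6.** *Let $H,K,L$ be pairwise transverse. Near a point of $(H\cap K\cap L)^\circ$, the idempotents $\varepsilon_L$ of $M^H$ and of $M^K$ induce the same idempotent on $M^{HK}$.*

*Proof.* Both are the spectral projector, for the eigenvalue $t_L^{d_L}$, of the monodromy of $M^{HK}$ around $H\cap K\cap L$. ∎

**Lemma 7.** *Suppose Theorem 2 holds for $W$. For any BMW system, $\mathcal E$ is spanned by words $cw$ and $c'jcw$, where $w\in W$, $j$ is a jump, and $c,c'$ belong to categories $\mathcal T_H$.*

*Proof.* It suffices to treat the system with fibre $\Lambda(W)$. Its morphism modules are finite and reduce modulo $h$ to the spaces (1). Transports reduce to the identity. So $e_Tw$ is, up to a scalar, the reduction of a word with no jump if $wH=H'$, and with one jump otherwise. Apply Nakayama's lemma. ∎

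Lemma 7 applies in rank at most two. Combined with Proposition 4(c), it gives the following for every $W$ and every BMW system:
$$\mathcal E\text{ is generated by }W,\text{ transports along }Z,\text{ and jumps.}\tag{5}$$

## 5. Proof of Theorem 2

Let $M$ have fibre $\Lambda=\Lambda(W)$. By Proposition 4(a), $\Lambda$ is spanned by finitely many segments together with marked paths. Apply Proposition 4(b) to both ends of a marked path. This shows that $\Lambda$ is finite if the morphism modules of $\mathcal E$ are finite. By Lemma 3, either finiteness statement proves the theorem.

We use induction on the rank.

### Rank at least four

By Lemma 5(b) and induction, each $\mathcal T_H$ has finite morphism modules. Elements of $W$ can be moved to the right end of any word. So words with at most one jump span finite modules. By (5), it suffices to reduce a word
$$j_2\,c\,j_1,\qquad j_1:H\to K,\quad c\in\mathcal T_K,\quad j_2:K\to H',$$
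to words with at most one jump.

Its middle part $\mathrm{pr}\circ c\circ\mathrm{in}:M^{HK}\to M^{KH'}$ is an operator between hyperplanes for the BMW system $M^K$ of $W^K$. By Lemma 7 for $W^K$, it is a combination of words $c_1w$ and $c_2jc_1w$ for that system. Move $w$ to the right and rename $wH$ as $H$.

The operator $c_1$ is built from transports along $H\cap K$ and idempotents $\varepsilon_L$, with $L$ transverse to both $H$ and $K$. The transports can be perturbed into $(H\cap K)^\circ$ and then pushed off into $H^\circ$. The idempotents also come from $M^H$, by Lemma 6. Hence $c_1\circ\mathrm{pr}=\mathrm{pr}\circ c_1'$ for some $c_1'\in\mathcal T_H$. Similarly $\mathrm{in}\circ c_2=c_2'\circ\mathrm{in}$ for some $c_2'\in\mathcal T_{H'}$.

If $j$ is absent, what remains is $\varepsilon_K\in\mathcal T_H$. Otherwise what remains is $\mathrm{in}\circ j\circ\mathrm{pr}$. This is local at a point of $(H\cap K\cap H')^\circ$, whose stabiliser has rank three. Lemma 7 for that stabiliser expresses it by words with at most one jump. This completes the inductive step.

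### Rank three

If $W$ is reducible, $\Lambda$ is a quotient of a tensor product of finite algebras. So let $W$ be irreducible.

Apply Proposition 4(a) to the systems $M^H$ of Lemma 5(a). Together with (5), this shows that $\mathcal E$ is finite modulo words containing a jump. Hence $\Lambda/I$ is finite, where $I$ is the ideal generated by the products $\varepsilon_H\varepsilon_K$ at transverse intersections.

The groups $G(m,m,3)$ with $m\ge3$, $G_{24}$ and $G_{27}$ have no transverse pairs [Ma2, §1.2], so for them $I=0$. The remaining groups are $G(m,p,3)$ with $p<m$, and $G_{26}$, $A_3$, $H_3$, $G_{25}$.

Each of these has braided reflections $\sigma_1,\sigma_2,\sigma_3$, around hyperplanes $H_1,H_2,H_3$, with two properties. Any two of them lie in a local braid group of rank two. And every transverse pair is conjugate to $\{H_1,H_3\}$. For $G(m,p,3)$, take the walls $x_1=0$, $x_1=x_2$, $x_2=x_3$ of the real cone $0<x_1<x_2<x_3$. For the other groups take the Artin generators; $G_{25}$ and $G_{26}$ have the discriminants of types $A_3$ and $B_3$ respectively [OS].

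Write $\varepsilon_i=\varepsilon(\sigma_i)$ and $e_i=e_{H_i}$. Write $\Lambda_i$ and $\Lambda_{ij}$ for the images of the local algebras. Then $I=\Lambda\varepsilon_1\varepsilon_3\Lambda$.

**The groups $G(m,p,3)$ with $p<m$, and $G_{26}$.** The rank-two group at $H_1\cap H_2$ is irreducible, and $H_1,H_2$ are not conjugate in it. So $\varepsilon_2\varepsilon_1=0$, by (1) and Nakayama's lemma.

The group at $H_2\cap H_3$ is $S_3$ or $G_4$. In $S_3$ we have $e_2e_3=\mu_sse_3$ for a single reflection $s$. In $G_4$, two reflections $s,s'$ take $H_3$ to $H_2$. They are not conjugate, since their images in $G_4/\{\pm1\}$, the alternating group on the four lines, are not. The stabiliser of $H_3$ is $W_{H_3}\times\{\pm1\}$. So
$$e_2e_3=s(\mu_s+\mu_{s'}\zeta)e_3$$
with $\zeta$ central and $\zeta^2=1$. The middle factor is invertible because $\mu_s\ne\pm\mu_{s'}$.

The same holds with $2$ and $3$ exchanged. So in both cases $\varepsilon_3\varepsilon_2\varepsilon_3$ is invertible modulo $h$, and hence invertible, in $\varepsilon_3\Lambda_{23}\varepsilon_3$. But $\varepsilon_3\varepsilon_2\varepsilon_3\varepsilon_1=\varepsilon_3\varepsilon_2\varepsilon_1\varepsilon_3=0$. Thus $I=0$.

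**The groups $A_3$ and $H_3$.** Number the generators so that $m_{23}=3$ and $m_{12}\in\{3,5\}$. Then
$$\Lambda_{23}\varepsilon_3=\Lambda_2\varepsilon_3,\qquad \Lambda_{12}\varepsilon_1=\Lambda_1\Lambda_2\varepsilon_1 .$$
It suffices to check this modulo $h$. For an odd dihedral group, $\mathrm{Br}\cdot e_1$ is spanned by one element $we_1$ for each line $wH_1$. The elements $e_1,s_2e_1,e_2e_1$ give three consecutive lines, and applying $s_1$ gives the other two when $m=5$.

Put $U=\Lambda_1\Lambda_2\varepsilon_1\varepsilon_3=\Lambda_{12}\varepsilon_1\varepsilon_3$. It is stable under $\Lambda_{12}$, and
$$\Lambda_3U\subset\Lambda_1\Lambda_{23}\varepsilon_3\varepsilon_1=U .$$
So $\Lambda\varepsilon_1\varepsilon_3=U$ is finite. Likewise $\varepsilon_1\varepsilon_3\Lambda$ is finite, and therefore so is $I$.

**The group $G_{25}$.** Its twelve hyperplanes form four orthogonal triples, and two hyperplanes are transverse exactly when they lie in the same triple. Each $W^H$ is $(\mathbb Z/3)^2$. So $\mathcal T_H$ has finite commutative endomorphism algebras.

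For a triple $\{H,K,L\}$, put $N_H=\varepsilon_K\varepsilon_LM^H$. The category $\mathcal T_H$ acts on it by scalars. By Lemma 6, jumps give isomorphisms $N_H\to N_K\to N_L\to N_H$. Let $\Theta$ be their composite.

A subword which jumps from $H$ to $K$ and returns directly to $H$ lies in $\mathcal T_H$, by Lemma 6. A word with at least two jumps and no such backtracking factors through the modules $N$ and runs around the triple in one direction. So it suffices to show that $\Theta$ and $\Theta^{-1}$ are integral over $\mathcal O$.

Here $B$ is the braid group on four strands. Put
$$\nu=(\sigma_1\sigma_2)^3,\qquad \nu'=(\sigma_2\sigma_3)^3,\qquad z=(\sigma_1\sigma_2\sigma_3)^4 .$$
The element $\nu$ is the central half-turn of a local group $G_4$. On $M^{H_1}$ it acts as a transport followed by the element $-1$ of that $G_4$. This element preserves $H_1$ and exchanges the other two members of its triple. The same holds for $\nu'$ and $H_3$.

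Identify $N_{H_1}$ and $N_{H_3}$ by a jump, as one submodule $N$ of $\varepsilon_1\varepsilon_3M$ at the base point. Then $\nu$ and $\nu'$ preserve $N$.

Let $\sigma=(\sigma_2\sigma_3)^{-1}\sigma_1\sigma_2\sigma_3$. It commutes with $\sigma_2$. The identities $z=\nu\sigma_3\sigma_2\sigma_1^2\sigma_2\sigma_3$ and $\nu'=\sigma_3\sigma_2^2\sigma_3\sigma_2^2$ give the lantern relation $\nu\nu'=z\sigma^{-2}\sigma_2^2$. Hence
$$(\nu\nu')^3=z^3\sigma^{-6}\sigma_2^6 .$$

This braid is pure. On $N$, the left side is a word of six jumps without backtracking, so it is a unit times $\Theta^{\pm2}$. On the right, $z^3$ is the full turn of $V$, which acts on $N$ by a unit scalar. The element $\sigma^{-6}\sigma_2^6$ and its inverse are products of commuting integral elements, so they are integral. Therefore $\Theta^{\pm1}$ is integral.

This completes the proof of Theorem 2. ∎

## 6. Proof of Theorem A

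Now take the $\mu_s$ and $\delta_H$ to be independent indeterminates, one for each class. The series (2) are then algebraically independent, apart from the normalisation. So we may embed $F$ in an algebraic closure $\overline{\mathbb K}$ of $\mathbb K$.

**Semisimplicity.** The algebra $\mathrm{Br}(W)$ is semisimple, and so is $\mathrm{Br}(P)$ for each parabolic $P$. For a single $\delta$ this is in [An]. In general, use the generators $e_H/\delta_H$ and let the $\delta_H$ tend to infinity with fixed ratios. This gives a finite algebra over a discrete valuation ring, which we divide by its torsion.

In the special fibre the new generators are commuting idempotents. So that fibre is a quotient of a skew group algebra of $W$ over a product of fields, and is semisimple. The trace form is therefore nondegenerate on both fibres.

**The ideals $J_P$.** Define $J_P=F[B(P)]\cap\ker\rho_P$.

**Lemma 8.** *If $P$ has rank at most two, then $J_P$ spans the kernel of $\rho_P$ over $\overline{\mathbb K}$.*

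*Proof.* If $P$ is a product of rank-one groups, the kernel is generated by the elements $(\sigma-t_H)f_H(\sigma)$. So let $P$ be irreducible of rank two.

A simple $\mathrm{Br}(P)$-module $U$ gives an absolutely irreducible representation of $B(P)$. If its character is $\chi$, its kernel is $\{a:\chi(ab)=0\text{ for all }b\in B(P)\}$. It therefore suffices to show that $\chi$ takes values in $F$.

The group $P/Z(P)$ acts on the projective line with three special orbits. Let $N_1,N_2,N_3\subset P$ be stabilisers of points in these orbits; they are abelian. The group $B(P)$ is generated by a central element and three local elements $g_1,g_2,g_3$ whose product is central.

The sum $\sum_H\tau_H$ acts on $U$ by a scalar, which is a rational combination of eigenvalues of the $\tau_H$. Up to a rational power of the exponential of $h$ times that scalar, $g_i$ is conjugate to $w_i\exp(ha_i\tau_i)$. Here $w_i\in N_i$, $a_i\in\mathbb Q$, and $\tau_i$ is the residue at the special point, which is zero if the point is not a hyperplane. So the central character and all eigenvalues of the $g_i$ lie in $F$.

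Let $E=\operatorname{End}U$. The equivariant Euler characteristic of the $2$-sphere gives
$$\sum_i\dim E^{N_i}=\dim E+2\dim E^P .$$

If all $e_H$ vanish on $U$, then $\dim E^P=1$. Otherwise, by (1), only one orbit of the $e_H$ acts nontrivially. By [Ma2, Theorem 1.1], $U$ is then induced from a linear character $\theta$ of the stabiliser of $H$, and $e_H$ has rank one with image of type $\theta$. By Frobenius reciprocity, $\theta$ has multiplicity $r=\dim E^P$ in $U$. Commuting with $e_H$ therefore lowers the dimension of one centraliser by $2(r-1)$.

In either case, the centralisers of $g_1,g_2,g_3$ have total dimension at least $\dim E+2$. By Katz's rigidity criterion [Ka, Theorem 1.1.2], an irreducible triple with given scalar product and this property is determined, up to simultaneous conjugation, by its three conjugacy classes. So $\chi$ is fixed by every automorphism of $\overline{\mathbb K}$ over $F$, and takes values in $F$. ∎

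Lemma 8 and Theorem 2 give
$$\mathrm{BMW}(W)\otimes_F\overline{\mathbb K}=A(W)\otimes_{\mathbb K}\overline{\mathbb K}\cong\mathrm{Br}(W)\otimes_{\Bbbk}\overline{\mathbb K}.$$
This proves part 2 of Theorem A, and $\Lambda(W)$ is the algebra required in part 3.

The isomorphism takes the ideal generated by the $f_H(\sigma)$ to the ideal generated by the $e_H$, which has codimension $|W|$. So the quotient is the whole Hecke algebra. This proves part 1. ∎

## 7. Proof of Theorem B

Every parabolic subgroup is conjugate to a standard one. So it suffices to treat a dihedral group with label $m\ge3$. By [Ma2, Theorem 1.1], its Brauer–Chen algebra has dimension $2m+m^2$.

The definitions of $E_a$ and $E_b$ give
$$cac=a+z_b\,c(1-E_b)+z_a\,c(1-E_a)c .\tag{6}$$
Iterating this gives
$$c^kac^k=a+\sum_{i=1}^k\Big(z_b\,c^i(1-E_b)c^{i-1}+z_a\,c^i(1-E_a)c^i\Big).\tag{7}$$

**The relations hold.** Consider a simple module on which $E_a\ne0$. Let $v$ span the image of $E_a$, and write $E_ac^iv=\gamma_iv$. The Coxeter element permutes each orbit of lines transitively. So, by reduction modulo $h$, the vectors $c^iv$ form a basis, where $0\le i<m$ if $m$ is odd and $0\le i<k$ if $m=2k$.

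Suppose $m=2k+1$. By (4), the full turn $c^m$ acts as $t_a^2$. We have $b=c^kac^{-k}$, so $E_b=c^kE_ac^{-k}$ and $c^kac^k=a^{-1}c^m$. Applying (7) to $v$ gives
$$\sum_{l=1}^{2k}c^lv=\sum_{i=1}^k\big(\gamma_i\,c^iv+\gamma_{i-1-k}\,c^{i+k}v\big).$$
Hence $\gamma_i=1$ for $1\le|i|\le k$.

Suppose $m=2k$. Then $E_b=0$ on this module. The reflection orthogonal to that of $a$ has parameter $q_{(k)}$. So, by (4), the half-turn $c^k$ acts by a scalar $\Delta$ equal to $t_aq_{(k)}$ or $-t_aq_{(k)}^{-1}$. Apply (7) to $v$ and take the coefficient of $c^iv$, for $0<i<k$. This gives $z_a\gamma_i=z_{(i)}+z_{(i+k)}\Delta$.

By semisimplicity, the relations of Theorem B hold in $\mathrm{BMW}(W)$.

**The relations suffice.** Let $A$ be the algebra they define. Let $L$ be the span of the elements $c^iE_a$, for $i\in\mathbb Z$. The first relation shows that $L$ is spanned by those with $0\le i<m$. The second gives $E_aL\subset L$.

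Also $E_bL\subset L$. For odd $m$ this follows from $E_b=c^kE_ac^{-k}$. For even $m$ we have $E_bL=0$, since the central element $c^k$ has disjoint sets of eigenvalues on the images of $E_a$ and $E_b$.

Now (6) gives $ac^iE_a\in L$ by induction on $i\ge0$. Hence $AE_a=L$. The relations are invariant under reversal of words, so $E_aA$ is spanned by the elements $E_a(ba)^j$ with $0\le j<m$.

For odd $m$, the ideal generated by $E_a$ contains $E_b$ and has dimension at most $m^2$. For even $m$, each of the two ideals has dimension at most $mk$, because $c^k$ is central. The quotient by $E_a$ and $E_b$ is the Hecke algebra. So $\dim A\le2m+m^2$, and the surjection $A\to\mathrm{BMW}(W)$ is an isomorphism. ∎

**Remark.** Chen's original Brauer algebra [Ch1] has one further relation in Coxeter type: $se_H=e_H$ when the hyperplane of $s$ is orthogonal but not transverse to $H$. In each even dihedral parabolic subgroup, this removes the simple modules with $\Delta=-t_aq_{(k)}^{-1}$. By Lemma 1 and Theorem A, its BMW deformation is obtained by adding $c^kE_a=t_aq_{(k)}E_a$ to the relations of Theorem B. I have not compared this presentation coefficient by coefficient with the one proposed for even labels in [Ch2].

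## References

* [An] I. Andreou, *The representations of the Brauer–Chen algebra*, arXiv:2404.16011.
* [BMR] M. Broué, G. Malle, R. Rouquier, *Complex reflection groups, braid groups, Hecke algebras*, J. reine angew. Math. 500 (1998).
* [CCPP] E. Chavli, M. Chlouveraki, G. Pfeiffer, K. Psaromiligkos, *The BMM symmetrising trace conjecture holds for all complex reflection groups*, arXiv:2611.21912.
* [Ch1] Z. Chen, *Flat connections and Brauer type algebras*, arXiv:1102.4389.
* [Ch2] Z. Chen, *Birman–Murakami–Wenzl type algebras for arbitrary Coxeter systems*, arXiv:1708.04833.
* [CGW1] A. M. Cohen, D. A. H. Gijsbers, D. B. Wales, *BMW algebras of simply laced type*, J. Algebra 286 (2005).
* [CGW2] A. M. Cohen, D. A. H. Gijsbers, D. B. Wales, *The Birman–Murakami–Wenzl algebras of type $D_n$*, arXiv:0704.2743.
* [CL] A. M. Cohen, S. Liu, *Brauer algebras of type B*, arXiv:1112.4954.
* [CW] A. M. Cohen, D. B. Wales, *The Birman–Murakami–Wenzl algebras of type $E_n$*, arXiv:1101.3544.
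* [HKTY] K. Honda, R. Krutowski, Y. Tian, T. Yuan, *Obstructions to smoothing orbicurves and orbifold Hecke algebras*, arXiv:2607.11572.
* [HO] R. Häring-Oldenburg, *Cyclotomic Birman–Murakami–Wenzl algebras*, J. Pure Appl. Algebra 161 (2001).
* [Ka] N. Katz, *Rigid Local Systems*, Ann. of Math. Studies 139, 1996.
* [Ma1] I. Marin, *Krammer representations for complex braid groups*, arXiv:0711.3096.
* [Ma2] I. Marin, *Truncations and extensions of the Brauer–Chen algebra*, arXiv:1901.06133.
* [MR] G. Malle, R. Rouquier, *Familles de caractères de groupes de réflexions complexes*, Represent. Theory 7 (2003).
* [Ne] G. Neaime, *Interval structures, Hecke algebras, and Krammer's representations for the complex braid groups $B(e,e,n)$*, arXiv:1812.03714.
* [OS] P. Orlik, L. Solomon, *Discriminants in the invariant theory of reflection groups*, Nagoya Math. J. 109 (1988).
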